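\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\triv}{\{1\}}
\newcommand{\inv}{^{-1}}
\newcommand{\ol}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CC}{\mathrm{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\con}{con}
\DeclareMathOperator{\para}{par}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\nub}{nub}
\DeclareMathOperator{\md}{mod}
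\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\height}{ht}

\begin{document}

\title[Commensurated subgroups of Kac--Moody groups]{Commensurated subgroups and completions\\ of Kac--Moody groups over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subgroup is commensurated if it is commensurable with all of its conjugates. We solve the commensurated subgroup problem of Margulis and Zimmer for a class of Kac--Moody groups over finite fields that includes all those of simply laced indefinite type: an infinite commensurated subgroup of infinite index is commensurable with one of the two standard Borel subgroups. Consequently, up to a compact normal subgroup, the two geometric completions are the only nondiscrete locally compact groups in which such a group can be dense. The proof uses a new linearity theorem for centralisers in totally disconnected locally compact groups.
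\end{abstract}

\maketitle

\section{Introduction}

A subgroup $H$ of a group $\Lambda$ is \textbf{commensurated} if $H\cap gHg\inv$ has finite index in $H$ for all $g\in\Lambda$. Such subgroups are exactly the preimages of compact open subgroups under homomorphisms from $\Lambda$ to totally disconnected locally compact (t.d.l.c.) groups. Margulis and Zimmer conjectured that Margulis' normal subgroup theorem extends to them: an infinite commensurated subgroup of a higher rank $S$-arithmetic group should be $S'$-arithmetic for some $S'\subseteq S$ (see \cite[\S1]{SW13}). For many isotropic groups this is a theorem of Venkataramana \cite{Ven87}, Shalom--Willis \cite{SW13}, or Shalom--Venkataramana--Willis \cite{SVW26}. Their proofs use unipotent elements and, in the last two papers, their distortion in characteristic zero.

The normal subgroup theorem itself holds well beyond arithmetic groups, since Bader and Shalom \cite{BS06} extended it to irreducible lattices in products of general locally compact groups. Minimal Kac--Moody groups over sufficiently large finite fields are such lattices \cite{CG99,Rem99}, and Caprace and R\'emy \cite{CR09} showed that those with irreducible, infinite, non-affine Weyl group are simple modulo their centre. These simple groups have two obvious commensurated subgroups, namely the Borel subgroups, which play the role of the $S'$-arithmetic subgroups. The Margulis--Zimmer problem asks whether there are any others.

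To our knowledge, the commensurated subgroups have not previously been determined for any non-linear irreducible lattice in a product of simple groups. The closest work we know of is by Le Boudec and Reid \cite{LBR26}, on finitely generated commensurated subgroups in commensurators of cocompact lattices. Complete classifications are available for certain groups of a different kind, such as Thompson's group $T$ \cite{LBW19}.

Let $A=(a_{ij})_{i,j\in I}$ be a generalised Cartan matrix, and let $\Lambda$ be the simply connected minimal Kac--Moody group of type $A$ over the finite field $\bF_q$. Write $B_\pm$ for its standard Borel subgroups and $G_\pm$ for its geometric completions. We call $A$ \textbf{$2$-spherical} if $a_{ij}a_{ji}\le3$ for all $i\ne j$, and \textbf{simply laced} if $a_{ij}\in\{0,-1\}$ for all $i\neq j$.

\begin{theorem}\label{thm:main}
Suppose that:
\begin{enumerate}[(a)]
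\item $A$ is indecomposable and $2$-spherical, and $q>|a_{ij}|$ for all $i\ne j$;
\item some proper subset $J\subsetneq I$ is of simply laced affine type.
\end{enumerate}
Then every commensurated subgroup of $\Lambda$ is commensurable with exactly one of $\triv$, $B_+$, $B_-$ and $\Lambda$.
\end{theorem}

A simply laced diagram that is not of finite type has an induced subdiagram of affine type. The problem is therefore completely solved in the simply laced indefinite case, which includes $E_{10}$ and $E_{11}$. There is no restriction on the finite field, so $\Lambda$ need not even be a lattice in $G_+\times G_-$.

\begin{corollary}
If $A$ is indecomposable, simply laced and of indefinite type, then for every $q$ the group $\Lambda$ has exactly four commensurability classes of commensurated subgroups.
\end{corollary}

Theorem~\ref{thm:main} yields a superrigidity statement in which the target is an arbitrary locally compact group.

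\begin{theorem}\label{thm:completions}
Assume \textup{(a)} and \textup{(b)}. Let $\varphi\colon\Lambda\to L$ be a homomorphism with dense image to a nondiscrete locally compact group. Then for some sign $\epsilon$ there is a continuous open surjective homomorphism $\pi\colon L\to G_\epsilon$ with compact kernel such that $\pi\circ\varphi$ is the natural map $\Lambda\to G_\epsilon$.
\end{theorem}

The main difficulty is that an unknown commensurated subgroup has no evident reason to meet any subgroup that we understand. We overcome it with the following general result. For an element $g$ of a t.d.l.c.\ group $L$, let $D_g$ be the closed subgroup generated by the contraction groups of $g$ and $g\inv$. This is the closure of the relative Tits core of $g$ in the sense of Reid \cite{Rei16}. By a \textbf{linear homomorphism} we mean an abstract homomorphism to a finite product $\GL_{d_1}(K_1)\times\dots\times\GL_{d_r}(K_r)$, where $K_1,\dots,K_r$ are fields.

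\begin{theorem}\label{thm:centraliser}
Let $L$ be a second countable t.d.l.c.\ group and let $g\in L$. There is a linear homomorphism $\rho$ defined on the centraliser $\CC_L(g)$ such that $\{m^nxm^{-n}\mid n\in\bZ\}$ is relatively compact for all $m\in\ker\rho$ and $x\in D_g$.
\end{theorem}

We apply this to a suitable $g\in B_+$, in the completion $L$ defined by a commensurated subgroup $H$. Using the description of locally normal subgroups of $G_-$ due to Caprace, Marquis and Reid \cite{CMR22}, we show that $D_g$ is normal in $L$ unless $H$ is virtually contained in $B_-$. The centraliser of $g$ in $\Lambda$ is far from linear, and Theorem~\ref{thm:centraliser} then forces $D_g$ to be compact. It follows that $H$ virtually contains $B_+$.

\subsection{Structure of the article}
Sections~\ref{sec:tdlc} and~\ref{sec:KM} collect what we need about t.d.l.c.\ groups and Kac--Moody groups. Section~\ref{sec:centraliser}, which does not involve Kac--Moody theory, contains the proof of Theorem~\ref{thm:centraliser}. Theorems~\ref{thm:main} and~\ref{thm:completions} are proved in Section~\ref{sec:main}, which ends with the cases left open.

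\section{Preliminaries on t.d.l.c.\ groups}\label{sec:tdlc}

Except in the proof of Theorem~\ref{thm:completions}, all t.d.l.c.\ groups are second countable. A subset is \textbf{bounded} if it is relatively compact.

\subsection{Completions and bounded subgroups}
A subgroup $H$ is \textbf{virtually contained} in a subgroup $K$ if $[H:H\cap K]<\infty$. Two subgroups are \textbf{commensurable} if each is virtually contained in the other.

If $H$ is commensurated in a countable group $\Lambda$, the closure $L$ of the image of $\Lambda$ in $\mathrm{Sym}(\Lambda/H)$ is a t.d.l.c.\ group, called the \textbf{Schlichting completion}. The natural map $\varphi\colon\Lambda\to L$ has dense image, and $H=\varphi\inv(U)$ for a compact open subgroup $U$ \cite[\S3]{SW13}. A subgroup of $\Lambda$ has bounded image in $L$ if and only if it is virtually contained in $H$.

A locally compact group is \textbf{locally elliptic} if every compact subset generates a bounded subgroup. Every locally compact group has a largest closed normal locally elliptic subgroup, its \textbf{locally elliptic radical}, and the quotient by it has no nontrivial compact normal subgroup \cite[\S4.D]{CH16}.

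The next lemma is a case of U\v{s}akov's topological version of Dicman's lemma. We include the usual argument.

\begin{lemma}\label{lem:dicman}
Let $\Omega$ be a compact conjugation-invariant subset of a t.d.l.c.\ group, and suppose that there is a prime $p$ with $x^p=1$ for all $x\in\Omega$. Then $\la\Omega\ra$ is bounded.
\end{lemma}
\begin{proof}
We may assume that $1\in\Omega$. Take a compact open subgroup $V$ and write $\Omega V=x_1V\cup\dots\cup x_rV$ with $x_l\in\Omega$. Since $V\Omega=\Omega V$, each coset of $V$ in $\Omega^nV$ is represented by a word of length $n$ in the $x_l$. If $n>r(p-1)$, some letter occurs $p$ times. Moving these occurrences to the left replaces the other letters by conjugates, so $\Omega^nV\subseteq\Omega^{n-p}V$. Hence $\la\Omega\ra\subseteq\Omega^{r(p-1)}V$.
\end{proof}

\subsection{Contraction groups}
Let $\alpha$ be an automorphism of a t.d.l.c.\ group $L$. Set
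\begin{align*}
\con(\alpha)&=\{x\in L\mid \alpha^n(x)\to1\text{ as }n\to+\infty\},\\
\para(\alpha)&=\{x\in L\mid \{\alpha^n(x)\}_{n\ge0}\text{ is bounded}\},\qquad \lev(\alpha)=\para(\alpha)\cap\para(\alpha\inv).
\end{align*}
The \textbf{scale} $s(\alpha)$ is the least value of $[\alpha(U):\alpha(U)\cap U]$ over compact open subgroups $U$. Those attaining it are \textbf{tidy}, and their intersection is the compact group $\nub(\alpha)=\nub(\alpha\inv)$. We write $\md(\alpha)\in\bQ_{>0}$ for the factor by which $\alpha$ multiplies Haar measure. Elements of $L$ are regarded as automorphisms by conjugation. We shall use the following standard results.

\begin{enumerate}[(T1)]
\item The group $\para(\alpha)$ is closed, and contains every $x$ for which the sequence $(\alpha^n(x))_{n\ge0}$ has an accumulation point. Every tidy subgroup lies in $\para(\alpha\inv)\para(\alpha)$. (See \cite[Proposition~3]{Wil94} and \cite[\S2]{SW13}.)
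\item The group $\con(\alpha)$ is normal in $\para(\alpha)$, and $\para(\alpha)=\con(\alpha)\lev(\alpha)$. Moreover, $\ol{\con(\alpha)}=\con(\alpha)\nub(\alpha)$ and $\ol{\con(\alpha)}\cap\lev(\alpha)=\nub(\alpha)$. (See \cite[\S3]{BW04} and \cite{Wil14}.)
\item We have $\md(\alpha)=s(\alpha)/s(\alpha\inv)$, and $s(\alpha\inv)=1$ if and only if $\con(\alpha)$ is bounded. If $s(\alpha)=s(\alpha\inv)=1$, the tidy subgroups are the $\alpha$-stable compact open subgroups. (See \cite{Wil94} and \cite[\S3]{BW04}.)
\item If $\mathcal H$ is a finitely generated abelian group of automorphisms, there are finitely many homomorphisms $\chi_\nu\colon\mathcal H\to\bZ$ and integers $t_\nu\ge2$ such that
\[
s(\alpha)=\prod_\nu t_\nu^{\max(\chi_\nu(\alpha),0)}\qquad\text{for all }\alpha\in\mathcal H.
\]
(See \cite{Wil04}; the result is restated in \cite[\S2]{SW13}.)
\end{enumerate}

\begin{lemma}[{see \cite{Rei16}}]\label{lem:open}
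For $g\in L$, the set $D_g\lev(g)$ is an open subgroup of $L$ in which $D_g$ is normal.
\end{lemma}
\begin{proof}
By (T2), $\lev(g)$ normalises $D_g$, and $D_g\lev(g)$ contains $\para(g^{\pm1})$. By (T1), it contains a tidy subgroup.
\end{proof}

\begin{lemma}\label{lem:recurrent}
Suppose that $\lev(\alpha)=L$. Then:
\begin{enumerate}[(i)]
\item $\nub(\alpha)=\ol{\con(\alpha)}=\ol{\con(\alpha\inv)}$, and this group is normal in $L$;
\item $\alpha$ stabilises a compact open subgroup $U$, and has finite orbits on $L/U$ for every such $U$;
\item for each $x\in L/\nub(\alpha)$ we have $\alpha^{\pm n!}(x)\to x$ as $n\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from (T2). Part (ii) follows from (i), (T3) and the boundedness of the orbits. The $\alpha$-stable compact open subgroups are closed under finite intersections and intersect in $\nub(\alpha)$. They therefore form a neighbourhood base of $\nub(\alpha)$, so (ii) implies (iii).
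\end{proof}

The following use of Poincar\'e recurrence appears in \cite{CGGL26}.

\begin{lemma}\label{lem:poincare}
The support of an $\alpha$-invariant Borel probability measure on $L$ is contained in $\lev(\alpha)$.
\end{lemma}
\begin{proof}
Almost every point is recurrent for both $\alpha$ and $\alpha\inv$. By (T1), such points lie in the closed set $\lev(\alpha)$.
\end{proof}

\section{Preliminaries on Kac--Moody groups}\label{sec:KM}

From now on, $A$, $q$ and $J$ satisfy hypotheses (a) and (b) of Theorem~\ref{thm:main}, and $k=\bF_q$ has characteristic $p$. We refer to \cite{AB08,Mar18,Rem02} for background.

\subsection{Root groups and buildings}
Let $W$ be the Weyl group, $\Delta$ the set of real roots, and $\alpha_i$ ($i\in I$) the simple roots. Each $\alpha\in\Delta$ has a coroot $\alpha^\vee$, a reflection $r_\alpha\in W$ and a root group $U_\alpha\cong(k,+)$. We also view $\alpha$ as a half-space in the Coxeter complex of $W$, the positive roots being those that contain the fundamental chamber.

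The root groups generate $\Lambda$. Those of sign $\pm$ generate a subgroup $U_\pm$ of finite index in $B_\pm$. The group $\Lambda$ acts chamber-transitively, preserving types, on two locally finite buildings $X_\pm$, and $B_\pm$ is the stabiliser of a chamber $c_\pm$. In particular, $B_\pm$ is commensurated. The completion $G_\pm$ is the closure of the image of $\Lambda$ in $\mathrm{Aut}(X_\pm)$. For $K\subseteq I$, let $\Delta(K)$ be the set of real roots supported on $K$, and let $\Lambda_K$ be the group generated by the corresponding root groups.

\begin{enumerate}[(K1)]
\item We have $B_\pm\cap U_\mp=\triv$, so $B_+\cap B_-$ is finite. Any given chamber of $X_\pm$ is fixed by all but finitely many root groups of sign $\pm$ \cite[Lemma~7]{CR09}.
\item By (a), $U_\pm$ is generated by the finite groups $U_{\pm\alpha_i}$, $i\in I$ \cite{AM97}.
\item If $a_{ij}<0$, every nontrivial $p$-element of $\Lambda_{\{i,j\}}$ normally generates $\Lambda$. Hence so does every nontrivial element of a root group. Indeed, by (a) these rank two groups are quasisimple with centre of order prime to $p$, and the diagram is connected.
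\item For $\alpha,\beta\in\Delta$, the integers $\la\alpha,\beta^\vee\ra$ and $\la\beta,\alpha^\vee\ra$ have the same sign. Distinct roots are nested as half-spaces if and only if these integers are positive with product at least $4$. If $\alpha,\beta$ are nested and $\alpha+\beta\notin\Delta$, then $[U_\alpha,U_\beta]=\triv$.
\end{enumerate}

Let $U_J^\pm$ be the normal closure in $U_\pm$ of the root groups $U_\alpha$ with $\alpha\notin\Delta(J)$ of sign $\pm$. By the Levi decomposition \cite[6.2.2]{Rem02}, it is normalised by $B_\pm$ and by $\Lambda_J$, and $U_\pm=(U_\pm\cap\Lambda_J)U_J^\pm$. The group $U_\pm\cap\Lambda_J$ is generated by the root groups that it contains.

\begin{lemma}\label{lem:smooth}
Let $y\in U_J^\pm$. Every $x\in\Lambda_J$ that fixes $c_\mp$ and $yc_\mp$ commutes with $y$. In particular, the centraliser of $y$ in $B_\mp\cap\Lambda_J$ has finite index.
\end{lemma}
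\begin{proof}
The element $y\inv xyx\inv$ lies in $B_\mp\cap U_J^\pm=\triv$.
\end{proof}

\begin{lemma}\label{lem:fixed}
Every residue of $X_-$ stabilised by $U_J^-$ meets the $J$-residue of $c_-$.
\end{lemma}
\begin{proof}
The group $U_J^-$ fixes the projection $c$ of $c_-$ on such a residue. After applying an element of $B_-$, we may assume that $c=vc_-$ with $v\in W$. If $v\notin W_J$, there is a positive root $\alpha\notin\Delta(J)$ with $v\inv\alpha$ negative. Then $U_{-\alpha}\le U_J^-$ does not fix $c$, by (K1). So $v\in W_J$.
\end{proof}

\subsection{The affine subgroup}\label{subsec:affine}
We have $\Delta(J)=\{\zeta+n\delta\mid\zeta\in\Phi,\ n\in\bZ\}$, where $\delta$ is the null root and $\Phi$ is a finite irreducible simply laced root system of rank at least $2$. Let $\mathbf G$ be the simply connected Chevalley group of type $\Phi$. Then $\Lambda_J$ is a central extension of $\mathbf G(k[t,t\inv])$ by a finite group. The root subgroups of $\mathbf G$ lift to homomorphisms
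\[
x_\zeta\colon(k[t,t\inv],+)\to\Lambda_J\qquad(\zeta\in\Phi),
\]
which satisfy the Steinberg relations and $x_\zeta(kt^n)=U_{\zeta+n\delta}$.

In particular, for $\zeta,\xi\in\Phi$, some element of $\Lambda_J$ conjugates $x_\zeta(f)$ to $x_\xi(\pm f)$ for all $f$. For each unit $a$ of $k[t,t\inv]$ there is also an element $h_\xi(a)\in\Lambda_J$ with
\[
h_\xi(a)\,x_\zeta(f)\,h_\xi(a)\inv=x_\zeta\big(a^{\la\zeta,\xi^\vee\ra}f\big).
\]
The elements $h_\xi(a)$ with $a\in k^\times$ generate a finite group.

We use the following theorem of Kunyavski\u{\i}, Plotkin and Vavilov \cite{KPV23}, due to Nica \cite{Nic18} in type $A$.
\begin{enumerate}[(K1)]
\setcounter{enumi}{4}
\item Every element of $\mathbf G(k[t])$ is a product of a bounded number of root elements with parameters in $k[t]$.
\end{enumerate}

\subsection{Invariant residues}
Let $X=X_+$ or $X_-$. For $F\le\Lambda$, let $\rk(F)$ be the least rank of an $F$-invariant residue of $X$. Call $F$ \textbf{intermediate} (on $X$) if it stabilises a proper residue but no spherical residue. For $K\subseteq I$, let $K^\infty$ be the union of the non-spherical components of $K$, and let $K^\perp$ be the set of $i\in I$ with $a_{ij}=0$ for all $j\in K$.

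\begin{lemma}\label{lem:canonical}
To each intermediate subgroup $F$ one can attach a proper residue $\fr(F)$ of $X$ in such a way that:
\begin{enumerate}[(i)]
\item $\fr(gFg\inv)=g\,\fr(F)$ for all $g\in\Lambda$;
\item $\fr(F)=\fr(F')$ whenever $F\le F'$ are intermediate and $\rk(F)=\rk(F')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cR,\cR'$ be $F$-invariant residues of least rank, of types $K,K'$. The projection of each on the other is an $F$-invariant residue, so $\cR$ and $\cR'$ are parallel. The Weyl distance $v$ from $\cR$ to $\cR'$ therefore satisfies $v\inv Kv=K'$ \cite[Proposition~21.10]{MPW15}. By a theorem of Deodhar, in the form given in \cite[Lemma~3.2]{CMR22}, an element conjugating $K^\infty$ to a set of simple reflections lies in $W_{(K^\infty)^\perp}$. Hence $K^\infty=(K')^\infty$, and $\cR$ and $\cR'$ lie in the same residue of type $K^\infty\cup(K^\infty)^\perp$.

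Define $\fr(F)$ to be this residue. It is proper, because $\varnothing\ne K^\infty\ne I$ and $A$ is indecomposable. Since it does not depend on the choice of $\cR$, properties (i) and (ii) follow.
\end{proof}

\subsection{Locally normal subgroups}
A subgroup of a topological group is \textbf{locally normal} if it is normalised by an open subgroup. By \cite[Theorem~1.2]{CMR22}, every noncompact closed locally normal subgroup of $G_\pm$ lies in the stabiliser $P$ of some residue and contains a closed cocompact normal subgroup of $P$. We need the following consequence.

\begin{prop}\label{prop:CMR}
A closed locally normal subgroup of $G_\pm$ that stabilises no proper residue of $X_\pm$ is equal to $G_\pm$.
\end{prop}
\begin{proof}
The subgroup is noncompact, since a compact group fixes a point of the CAT(0) realisation of $X_\pm$ and so stabilises a spherical residue. Thus the theorem applies, necessarily with $P=G_\pm$. As $\Lambda$ is generated by its root groups, the noncompact group $G_\pm$ is topologically simple (see \cite[Proposition~3.4]{CMR22}), and the result follows.
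\end{proof}

\section{Centralisers acting on contraction groups}\label{sec:centraliser}

A \textbf{contracting triple} $(S,N,\theta)$ consists of a t.d.l.c.\ group $S$, an automorphism $\theta$, and a compact $\theta$-stable subgroup $N$ such that $\theta^n(x)N\to N$ in $S/N$ for all $x\in S$. The subgroup $N$ need not be normal. We shall deduce Theorem~\ref{thm:centraliser} from the following statement.

\begin{theorem}\label{thm:triple}
Let $(S,N,\theta)$ be a contracting triple, and let $M$ be a group acting on $S$ by automorphisms that commute with $\theta$. There is a linear homomorphism $\rho$ on $M$ such that $\con(m)\le N$ for all $m\in\ker\rho$.
\end{theorem}

Two lemmas are needed first.

\begin{lemma}\label{lem:V}
Let $(S,N,\theta)$ be a contracting triple. There is a compact open subgroup $V\ge N$ such that $\theta(V)\le V$, the groups $\theta^n(V)$ form a neighbourhood base of $N$, and $\bigcup_{n\in\bZ}\theta^{n}(V)=S$. For a closed $\theta$-stable subgroup $C$, put $\sigma(C)=[C\cap V:C\cap\theta(V)]$. Then:
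\begin{enumerate}[(i)]
\item every compact $\theta$-stable subgroup lies in $N$, and the only open $\theta$-stable subgroup containing $N$ is $S$;
\item every $\theta$-stable subgroup not contained in $N$ meets $V\setminus\theta(V)$;
\item if $N\le C\lneq C'$ are closed and $\theta$-stable, then $\sigma(C)<\sigma(C')$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $V_0\ge N$ be a compact open subgroup, and put $V=\bigcap_{n\ge0}\theta^{-n}(V_0)$. The compact groups $\theta^{-n}(V)$ increase with $n$ and cover $S$, so they are open by Baire's theorem. Thus every compact set is carried into $V_0$ by all sufficiently large powers of $\theta$. This holds for every choice of $V_0$, so the groups $\theta^n(V)$ form a neighbourhood base of $N$. Parts (i) and (ii) follow.

In (iii), clearly $\sigma(C)\le\sigma(C')$. Equality would give $C'\cap V=(C\cap V)(C'\cap\theta(V))$, and hence $C'\cap V\subseteq C\theta^n(V)$ for all $n$ by iteration. Then $C'\cap V\le CN=C$, and so $C'=C$.
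\end{proof}

Note that $\sigma(C)=\md(\theta|_C)\inv$ does not depend on $V$. Let $\mathcal N$ be the set of nontrivial closed $\theta$-stable normal subgroups of $S$.

\begin{lemma}\label{lem:minimal}
Suppose that $N$ contains no nontrivial normal subgroup of $S$. Then every member of $\mathcal N$ contains a minimal member, and distinct minimal members commute. Every infinite set of minimal members includes an abelian one.
\end{lemma}
\begin{proof}
All members of $\mathcal N$ meet the compact set $V\setminus\theta(V)$, so Zorn's lemma provides minimal members. Distinct minimal members intersect trivially, and hence commute.

Let $C_1,C_2,\dots$ be distinct minimal members. By Lemma~\ref{lem:V}(iii), ascending chains of closed $\theta$-stable subgroups containing $N$ terminate. So there are $l<l'$ such that the groups $E=\ol{C_1\cdots C_l}$ and $F=\ol{C_{l+1}\cdots C_{l'}}$ satisfy $C\le EN\cap FN$, where $C=C_{l'+1}$. The groups $E$, $F$ and $C$ commute pairwise. Given $c,c'\in C$, write $cN=eN$ and $c'N=fN$ with $e\in E$ and $f\in F$. Then
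\[
cc'N=cfN=fcN=feN=efN=ec'N=c'eN=c'cN.
\]
Thus the normal subgroup $[C,C]$ lies in $N$, and is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triple}]
We use induction on $\sigma(S)$. If $\sigma(S)=1$, then $S=N$ and there is nothing to prove. Assume that $\sigma(S)>1$.

By Lemma~\ref{lem:V}(i), $M$ stabilises $N$. After dividing by the core of $N$, we may assume that $N$ contains no nontrivial normal subgroup of $S$. It suffices to prove the theorem for a subgroup of finite index in $M$, since representations can be induced.

Suppose that a subgroup $M_0$ of finite index stabilises some $C\in\mathcal N$ with $CN\ne S$. We have $\sigma(CN)<\sigma(S)$ and $\sigma(S/C)=\sigma(S)/\sigma(C)<\sigma(S)$. By induction, we obtain linear homomorphisms on $M_0$ for the triples $(S/C,NC/C,\theta)$ and $(CN,N,\theta)$. Let $m$ lie in both kernels and let $x\in\con(m)$. The first triple gives $x\in CN$, and the second then gives $x\in N$. We may therefore assume that
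\begin{equation}\label{eq:primitive}
CN=S\quad\text{for every $C\in\mathcal N$ with finite $M$-orbit.}
\end{equation}

\emph{Case 1: some minimal member of $\mathcal N$ has infinite $M$-orbit.}
By Lemma~\ref{lem:minimal}, the closed subgroup $R$ generated by this orbit is abelian. By \eqref{eq:primitive}, we have $RN=S$. The group $R\cap N$ is normalised by $R$ and by $N$, so it is trivial. It follows that $\theta^n(x)\to1$ for all $x\in R$. It also follows from \eqref{eq:primitive} that $R$ has no nontrivial proper closed topologically characteristic subgroup.

If $R$ has an element of prime order $\ell$, then $R$ therefore has exponent $\ell$. In that case $R$ is a vector space over $\bF_\ell(\!(z)\!)$, with $z$ acting as $\theta$. Its dimension is finite, because the compact $\bF_\ell[\![z]\!]$-module $R\cap V$ is finite modulo $z$. The group $M$ acts linearly, and we let $\rho$ be this representation.

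Otherwise $R$ is a torsion-free contraction group. By \cite[Theorem~B]{GW10}, it is a finite product of topologically characteristic $\ell$-adic Lie groups, for various primes $\ell$. Let $\rho$ be the action of $M$ on their Lie algebras. An element of $\ker\rho$ fixes an open subgroup of $R$ pointwise and commutes with $\theta$, so it fixes $R$ pointwise.

In both cases, any $m\in\ker\rho$ acts trivially on $R$, and hence on $S/N$. For $x\in\con(m)$ we obtain $xN=m^n(x)N\to N$, so $x\in N$.

\emph{Case 2: every minimal member of $\mathcal N$ has finite $M$-orbit.}
Then $CN=S$ for all $C\in\mathcal N$. We take $\rho=\md\colon M\to\GL_1(\bQ)$. Suppose that $\md(m)=1$ and $\con(m)\not\le N$. As $\con(m)$ is $\theta$-stable, it is unbounded, so $s(m)=s(m\inv)>1$ by (T3).

Apply (T4) to $\la\theta,m\ra$. Since $s(\theta)=1$, we have $\chi_\nu(\theta)\le0$ for all $\nu$. For integers $a$ and $b>0$, the equality $s(\theta^am^b)=1$ holds if and only if
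\[
(a/b)\chi_\nu(\theta)+\chi_\nu(m)\le0\quad\text{for all }\nu.
\]
It fails for $a=0$. It holds for $b=1$ and large $a$, because then $\theta^am(V)\le V$. Hence there is a rational number $r>0$ such that it holds exactly when $a/b\ge r$.

Put $\eta=\theta^am^b$ with $a/b=r$. Then $s(\eta)=1$ and $\md(\eta)=\sigma(S)^{-a}<1$, so $\con(\eta)\neq\triv$ by (T3). Since $s(\eta)=1$, the group $\para(\eta)$ is open. It is $\theta$-stable and contains $N$, so it equals $S$. Thus $\ol{\con(\eta)}\in\mathcal N$ by (T2). The compact $\theta$-stable group $\nub(\eta)$ lies in $N$, so
\[
S=\ol{\con(\eta)}N=\con(\eta)N.
\]
Therefore $(S,N,\eta)$ is a contracting triple, and $\eta^n\theta\inv(V)\le V$ for large $n$ by Lemma~\ref{lem:V}. This gives $s(\theta^{na-1}m^{nb})=1$, although $(na-1)/(nb)<r$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:centraliser}]
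Let $S=\ol{\con(g)}$ and $N=\nub(g)$. By (T2), $(S,N,g)$ is a contracting triple, and $\CC_L(g)$ acts on $S$ by conjugation. Let $\rho_+$ be given by Theorem~\ref{thm:triple}, and let $m\in\ker\rho_+$. By (T3), $m$ normalises a compact open subgroup of $S$. Hence $\lev(m)\cap S$ is an open $g$-stable subgroup of $S$ containing $N$, and so equals $S$.

Define $\rho_-$ in the same way using $g\inv$, and put $\rho=(\rho_+,\rho_-)$. For $m\in\ker\rho$, the closed subgroup $\lev(m)$ contains $\con(g^{\pm1})$, and therefore contains $D_g$.
\end{proof}

\section{Commensurated subgroups and completions of Kac--Moody groups}\label{sec:main}

Every statement in this section remains true, with the same proof, when the two signs are exchanged and $t$ is replaced by $t\inv$. We fix $i\in I\setminus J$ and $j\in J$ with $a_{ij}<0$.

\subsection{Subgroups without invariant residues}

\begin{lemma}\label{lem:noresidue}
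Let $H\le\Lambda$ be commensurated and not virtually contained in $B_-$. Then no subgroup of finite index in $H$ stabilises a proper residue of $X_-$.
\end{lemma}
\begin{proof}
No such subgroup stabilises a spherical residue, since these are finite and all chamber stabilisers are commensurable. Choose $H'$ of finite index in $H$ with $\rk(H')$ least, and suppose that $\rk(H')<|I|$. For $g\in\Lambda$, the group $H''=H'\cap gH'g\inv$ has finite index in $H$, so it is intermediate with $\rk(H'')=\rk(H')$. Lemma~\ref{lem:canonical} gives $\fr(H')=\fr(H'')=g\,\fr(H')$. Thus $\Lambda$ stabilises a proper residue, which is absurd.
\end{proof}

\begin{lemma}\label{lem:over}
A commensurated subgroup $H$ that virtually contains $B_-$ is commensurable with $B_-$ or with $\Lambda$.
\end{lemma}
\begin{proof}
The closure of the image of $H$ in $G_-$ is open. If $H$ is not virtually contained in $B_-$, this closure is $G_-$ by Lemma~\ref{lem:noresidue} and Proposition~\ref{prop:CMR}. Then $\Lambda=HB_-$, and $H$ has finite index.
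\end{proof}

The next result plays the part that the Raghunathan--Venkataramana theorem on unipotent radicals plays in \cite{SVW26}.

\begin{prop}\label{prop:radical}
Let $U_J^-\le E\le\Lambda$, and suppose that no subgroup of finite index in $E$ stabilises a proper residue of $X_-$. Then $E=\Lambda$.
\end{prop}
\begin{proof}
For a finite subset $F\subseteq E$, put $N_F=\la eU_J^-e\inv\mid e\in F\ra$. Let $\cR$ be the $J$-residue of $c_-$. By Lemma~\ref{lem:fixed}, an $N_F$-invariant residue meets $e\cR$ for every $e\in F$. The $E$-orbit of $\cR$ is an infinite set of pairwise disjoint residues, whereas spherical residues have a bounded number of chambers. So $N_F$ stabilises no spherical residue once $F$ is large enough. Choose such an $F$ with $\rk(N_F)$ as large as possible.

Suppose that $\rk(N_F)<|I|$, and let $e\in E$. The groups $N_F$, $N_{eF}=eN_Fe\inv$ and $N_{F\cup eF}$ are intermediate and have the same value of $\rk$. By Lemma~\ref{lem:canonical},
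\[
\fr(N_F)=\fr(N_{F\cup eF})=e\,\fr(N_F).
\]
This contradicts the hypothesis on $E$. Hence $N_F$ stabilises no proper residue.

The group $N_F$ is normalised by $\bigcap_{e\in F}eB_-e\inv$, so the closure of its image in $G_-$ is locally normal. By Proposition~\ref{prop:CMR}, this closure is $G_-$. Therefore $\Lambda=EB_-$. As in Tits' simplicity argument, $E$ now contains every conjugate of $U_J^-$, and (K3) gives $E=\Lambda$.
\end{proof}

\subsection{Test elements}

\begin{definition}
A \textbf{positive test element} is an element of $\la x_\zeta(tk[t]),x_{-\zeta}(tk[t])\ra$, for some $\zeta\in\Phi$, whose image in the corresponding subgroup $\SL_2(k[t])$ of $\mathbf G(k[t])$ has non-constant trace. \textbf{Negative test elements} are defined in the same way with $t\inv$ in place of $t$.
\end{definition}

Positive test elements lie in $U_+\cap\Lambda_J$. A single one detects whether $B_+$ has bounded image.

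\begin{prop}\label{prop:test}
Let $\varphi\colon\Lambda\to L$ be a homomorphism to a t.d.l.c.\ group. If $\lev(\varphi(g))=L$ for some positive test element $g$, then $\varphi(B_+)$ is bounded.
\end{prop}
\begin{proof}
\emph{Step 1: $\varphi(x_\xi(k[t]))$ is bounded for every $\xi\in\Phi$.}
We begin with the classical extraction of root elements by commutators. Let $\zeta$ be the root associated with $g$, and choose $\eta\in\Phi$ with $\eta+\zeta\in\Phi$. The element $g$ normalises $x_\eta(k[t])x_{\eta+\zeta}(k[t])\cong k[t]^2$, and acts on it through the natural representation of $\SL_2(k[t])$. Its eigenvalues are not roots of unity, so the $\la g\ra$-orbit of $x_\eta(1)$ is infinite. By hypothesis, this orbit has bounded image in $L$.

The commutators of $x_\eta(f)x_{\eta+\zeta}(f')$ with $x_\zeta(1)$ and with $x_{-\zeta}(1)$ are $x_{\eta+\zeta}(\pm f)$ and $x_\eta(\pm f')$ respectively. Hence for some $\xi\in\Phi$, and then for every $\xi$ by conjugation, an infinite subset of $x_\xi(k[t])$ has bounded image.

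Fix $\xi$, and choose $\xi'\in\Phi$ with $\la\xi,\xi'^\vee\ra=1$. Let $U\le L$ be a compact open subgroup normalised by all $\varphi(h_{\xi'}(a))$ with $a\in k^\times$. Then
\[
P=\{f\in k[t]\mid\varphi(x_\xi(f))\in U\}
\]
is a $k$-subspace, and it is infinite by the pigeonhole principle. Since $\varphi(h_{\xi'}(t))$ commensurates $U$, the subspace $\{f\in P\mid tf\in P\}$ has finite codimension in $P$. So, with finitely many exceptions, whenever $d$ is the degree of an element of $P$, so is $d+1$. All large degrees therefore occur in $P$. Thus $P$ has finite index in $k[t]$, which proves Step~1.

By (K5), it follows that $\varphi(B_+\cap\Lambda_J)$ is bounded. Now put $w=\prod_{\xi>0}h_\xi(t)$, so that
\begin{equation}\label{eq:w}
w\,x_\xi(f)\,w\inv=x_\xi\big(t^{2\height(\xi)}f\big)\qquad(\xi\in\Phi,\ f\in k[t,t\inv]).
\end{equation}

\emph{Step 2: $\varphi(U_J^+)\le\lev(\varphi(w))$.}
Let $L_J$ be the closure of the diagonal image of $\Lambda_J$ in $L\times G_+$. It is unimodular, since $\Lambda_J$ is generated by finite groups. It acts transitively on the $J$-residue of $c_+$. The stabiliser of $c_+$ is open and is the closure of the image of $B_+\cap\Lambda_J$, so it is compact.

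By the Birkhoff decomposition, the chambers $vc_+$ ($v\in W_J$) represent the orbits of $B_-\cap\Lambda_J$ on this residue. In the image of that group, the stabiliser of $vc_+$ is finite of order at least $q^{\ell(v)}$, where $\ell$ denotes word length. Since $W_J$ has polynomial growth, $\sum_{v\in W_J}q^{-\ell(v)}<\infty$. As in \cite{CG99,Rem99}, the image of $B_-\cap\Lambda_J$ is therefore a lattice in $L_J$.

Let $y\in U_J^+$. By Lemma~\ref{lem:smooth}, the image $\Gamma$ of its centraliser in $B_-\cap\Lambda_J$ is also a lattice. Push the invariant probability measure on $L_J/\Gamma$ forward by the continuous map
\[
(x,x')\Gamma\mapsto x\varphi(y)x\inv\qquad(x\in L,\ x'\in G_+).
\]
The resulting measure on $L$ is invariant under conjugation by $\varphi(w)$, and has $\varphi(y)$ in its support. Now apply Lemma~\ref{lem:poincare}.

\emph{Step 3: $\varphi([\Lambda_J,U_J^+])$ lies in a compact subgroup normalised by $\varphi(U_+)$.}
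Let $Q=\ol{\varphi(U_J^+)}$, which is normalised by $\varphi(\Lambda_J)$. By Step~2, Lemma~\ref{lem:recurrent} applies to the action of $\varphi(w)$ on $Q$. Hence
\[
N=\ol{\con(\varphi(w))\cap Q}=\ol{\con(\varphi(w)\inv)\cap Q}
\]
is a compact normal subgroup of $Q$.

Let $u=x_\xi(f)$ with $f\in k[t,t\inv]$, and let $\epsilon=\pm1$ be the sign of $\xi$. By Step~1 and \eqref{eq:w}, we have $\varphi(u)\in\para(\varphi(w)^\epsilon)$. So $\varphi(u)$ normalises $N$, by (T2). Such elements $u$ generate $\Lambda_J$. Therefore $N$ is normalised by $\varphi(\Lambda_JU_J^+)$, which contains $\varphi(U_+)$.

Now let $y\in U_J^+$. By \eqref{eq:w}, (K1) and Lemma~\ref{lem:smooth}, the element $w^{-\epsilon n}uw^{\epsilon n}$ commutes with $y$ for all large $n$. Equivalently, $u$ commutes with $w^{\epsilon n}yw^{-\epsilon n}$. By Lemma~\ref{lem:recurrent}(iii), the images of the latter elements in $Q/N$ have a subsequence converging to $\varphi(y)N$. Hence $\varphi([u,y])\in N$, as required.

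\emph{Step 4: conclusion.}
Let $F$ be the set of $x\in\Lambda$ for which $\{\varphi(uxu\inv)\mid u\in U_+\}$ is bounded. This is a subgroup, and it is normal because $U_+$ is commensurated. By Step~3, it contains $[U_{\alpha_j},U_{\alpha_i}]$, a nontrivial $p$-subgroup of $\Lambda_{\{i,j\}}$. So $F=\Lambda$ by (K3).

The $U_+$-conjugates of the simple root groups thus form a set with bounded image. Apply Lemma~\ref{lem:dicman} to the closure of this image in the group $\ol{\varphi(U_+)}$. By (K2), $\varphi(U_+)$ is bounded, and hence so is $\varphi(B_+)$.
\end{proof}

\subsection{Centralisers}
We next construct a test element with a non-linear centraliser. The contrast between commuting and non-commuting translates of root groups is the one exploited by Caprace and R\'emy in \cite{CR09}.

We have $\la\delta,\alpha_i^\vee\ra<0$. By (K4), for every $\xi\in\Phi$ and all large $d$, the roots $\xi-d\delta$ and $\alpha_i$ are nested. Only $\alpha_i$ contains the fundamental chamber. We can therefore fix $n\ge2$ such that
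\begin{equation}\label{eq:nested}
\xi-d\delta\subsetneq\alpha_i\qquad\text{for all }\xi\in\Phi\text{ and }d\ge n-1.
\end{equation}

\begin{lemma}\label{lem:commute}
The group $\Gamma_0=\la x_\xi(kt^{-n})\mid\xi\in\Phi\ra$ commutes with $U_\beta$ for every root $\beta\supseteq\alpha_i$.
\end{lemma}
\begin{proof}
Let $\gamma=\xi-n\delta$. By (K4), it suffices to show that $\psi=\gamma+\beta$ is not a real root. Suppose that it is. Then $\la\psi,\gamma^\vee\ra$ and $\la\psi,\beta^\vee\ra$ are positive. Hence $\la\gamma,\psi^\vee\ra$ and $\la\beta,\psi^\vee\ra$ are positive integers with sum $2$. So $r_\psi\beta=-\gamma$, and passing to coroots gives
\[
\gamma^\vee+\beta^\vee=(2+a)\psi^\vee,\qquad\text{where }a=\la\gamma,\beta^\vee\ra>0.
\]
As $\la\delta,\gamma^\vee\ra=0$, the integer $b=-\la\delta,\beta^\vee\ra$ is divisible by $2+a$.

On the other hand, by \eqref{eq:nested} and (K4), the roots $\pm\xi-n\delta$ and $\gamma+\delta$ all pair positively with $\beta^\vee$. The first two give $b>0$, and the third gives $b<a$. This is a contradiction.
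\end{proof}

\begin{prop}\label{prop:nonlinear}
There is a positive test element $g$ such that the kernel of every linear homomorphism on $\CC_\Lambda(g)$ contains a nontrivial element of a root group and a conjugate of a negative test element.
\end{prop}
\begin{proof}
Choose $\zeta_1,\zeta_2\in\Phi$ with $\zeta=\zeta_1+\zeta_2\in\Phi$, and put $\gamma=\zeta_1-n\delta$. By \eqref{eq:nested}, there is a translation $\tau\in W_J$ with $\tau\inv(-\gamma)\subseteq\alpha_i$. For the same reason, there is then an integer $d\ge1$ with $\tau\inv(\mp\zeta-d\delta)\subseteq\alpha_i$ for both signs. Put $v=\tau r_{\alpha_i}$, so that $v\alpha_i=-\tau\alpha_i$. Taking complements, we obtain
\[
v\alpha_i\subseteq\gamma\subseteq\alpha_i\qquad\text{and}\qquad v\alpha_i\subseteq\pm\zeta+d\delta.
\]
Consequently
\begin{equation}\label{eq:chain}
v^l\alpha_i\subseteq\pm\zeta+d\delta\qquad\text{and}\qquad v^{l'}\alpha_i\subseteq v^l\gamma\qquad\text{for all }l'>l\ge1.
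\end{equation}

Let $g=x_\zeta(t^d)x_{-\zeta}(t^d)$. Its trace is $2+t^{2d}$, so it is a positive test element. Let $\tilde v\in\Lambda$ represent $v$. For $l\ge1$, put
\[
\Gamma_l=\tilde v^l\Gamma_0\tilde v^{-l},\qquad a_l=\tilde v^lx_{\zeta_1}(t^{-n})\tilde v^{-l},\qquad b_l=\tilde v^lx_{\zeta_2}(t^{-n})\tilde v^{-l}.
\]
Then $a_l,b_l\in\Gamma_l$ and $a_l\in U_{v^l\gamma}$. By Lemma~\ref{lem:commute} and \eqref{eq:chain}, each $\Gamma_l$ centralises $g$, and $b_{l'}$ commutes with $a_l$ whenever $l'>l$.

Let $\rho$ be a linear homomorphism on $\CC_\Lambda(g)$. In the corresponding product of matrix algebras, the centralisers of the sets $\{\rho(a_1),\dots,\rho(a_l)\}$ form a descending chain, which terminates by dimension. So for some $l\ge2$, everything that commutes with $\rho(a_1),\dots,\rho(a_{l-1})$ also commutes with $\rho(a_l)$. This applies to $\rho(b_l)$. Hence $\tilde v^lz\tilde v^{-l}\in\ker\rho$, where $z=x_\zeta(t^{-2n})$.

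The element $y=x_{-\zeta}(t^{-n})$ lies in $\Gamma_0$, so $\ker\rho$ also contains $\tilde v^l(zyzy\inv)\tilde v^{-l}$. The trace of $zyzy\inv$ is $2-t^{-6n}$, so $zyzy\inv$ is a negative test element.
\end{proof}

\subsection{Endgame}

\begin{theorem}\label{thm:dichotomy}
If a commensurated subgroup $H\le\Lambda$ is not virtually contained in $B_-$, then it virtually contains $B_+$.
\end{theorem}
\begin{proof}
Let $\varphi\colon\Lambda\to L$ be the Schlichting completion, with $H=\varphi\inv(U)$. Let $g$ be as in Proposition~\ref{prop:nonlinear}, and put $D=D_{\varphi(g)}$.

\emph{Step 1: $D$ is normal in $L$, and $B_+$ has bounded image in $L/D$.}
By Lemma~\ref{lem:open}, $O=D\lev(\varphi(g))$ is an open subgroup. So $E=\varphi\inv(O)$ virtually contains $H$. By Lemma~\ref{lem:smooth}, every element of $U_J^-$ commutes with a positive power of $g$, so $U_J^-\le E$. Lemma~\ref{lem:noresidue} and Proposition~\ref{prop:radical} give $E=\Lambda$, and hence $O=L$. Thus $D$ is normal, and $g$ has bounded orbits under conjugation on $L/D$. Now apply Proposition~\ref{prop:test} to $\Lambda\to L/D$.

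It remains to show that $D$ is compact.

\emph{Step 2: $D$ is compactly generated.}
The group $H_1=\varphi\inv(UD)$ is commensurated, and it virtually contains $B_+$ by Step~1. By Lemma~\ref{lem:over}, it is commensurable with $B_+$ or $\Lambda$, so it is finitely generated by (K2). Its image is dense in $UD$. Hence $UD$ is compactly generated, and so is its closed cocompact subgroup $D$.

\emph{Step 3: a second commensurated subgroup.}
Let $D'$ be the quotient of $D$ by its locally elliptic radical. The group $L$ acts continuously on $D'$ by automorphisms. By Theorem~\ref{thm:centraliser} and Proposition~\ref{prop:nonlinear}, some conjugate $g'$ of a negative test element has bounded orbits on $D$, and hence on $D'$. By Lemma~\ref{lem:recurrent}(ii), $g'$ stabilises a compact open subgroup $V\le D'$ and has finite orbits on $D'/V$.

Choose a compact symmetric generating set $\Sigma=V\Sigma V$ of $D'$ containing $V$, and put
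\[
H_2=\{\lambda\in\Lambda\mid\lambda\cdot V=V\text{ and }\lambda\cdot\Sigma=\Sigma\}.
\]
Then $H_2$ contains a positive power of $g'$. It also virtually contains $H$, since a compact open subset of $D'$ has open stabiliser in $L$.

The group $H_2$ preserves each set $\Sigma^r$ and each compact open subgroup $V_r=\bigcap_{x\in\Sigma^r}xVx\inv$. The $V_r$ form a base of identity neighbourhoods, because $D'$ has no nontrivial compact normal subgroup. So every compact open subset of $D'$ is, for some $r$, a union of cosets of $V_r$ inside $\Sigma^r$, and therefore has finite $H_2$-orbit. Applying this to $\lambda\cdot V$ and $\lambda\cdot\Sigma$ for $\lambda\in\Lambda$ shows that $H_2$ is commensurated.

\emph{Step 4: $D$ is compact.}
In the Schlichting completion defined by $H_2$, the element $g'$ and all its conjugates generate bounded cyclic subgroups. By the negative version of Proposition~\ref{prop:test}, $H_2$ virtually contains $B_-$. It is not commensurable with $B_-$, because it virtually contains $H$. By Lemma~\ref{lem:over}, $H_2$ has finite index in $\Lambda$.

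Thus a positive power of $g$ preserves every $V_r$. The contraction groups of $g^{\pm1}$ in $D'$ are therefore trivial. But they generate a dense subgroup of $D'$, by the definition of $D$. Hence $D'=\triv$, so $D$ is locally elliptic. By Step~2, $D$ is compact.

By Step~1, $\varphi(B_+)$ is now bounded in $L$, so $B_+$ is virtually contained in $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be commensurated. If $H$ is virtually contained in both $B_+$ and $B_-$, it is finite by (K1). Otherwise, Theorem~\ref{thm:dichotomy} shows that $H$ virtually contains $B_\epsilon$ for some sign $\epsilon$. By Lemma~\ref{lem:over}, it is then commensurable with $B_\epsilon$ or with $\Lambda$. The four classes are distinct, because $B_+$ and $B_-$ are infinite and have finite intersection.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:completions}]
By Proposition~\ref{prop:nonlinear} and (K3), every finite-dimensional linear representation of $\Lambda$ is trivial. Hence so is every homomorphism from $\Lambda$ to an abelian group or to a compact group.

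Let $L^\circ$ be the identity component of $L$. By the Gleason--Yamabe theorem, it has a largest compact normal subgroup $C$, and $L^\circ/C$ is a Lie group. The group $\Lambda$ acts trivially on its Lie algebra. So $L^\circ/C$ is central in $L/C$, and is isomorphic to $\bR^d$ for some $d$.

Let $O$ be the preimage in $L$ of a compact open subgroup of $L/L^\circ$. Then $H=\varphi\inv(O)$ is commensurated, and it is infinite because $L$ is nondiscrete. If $H$ had finite index, then $L/L^\circ$ would be compact. By the first paragraph, $L/L^\circ$, $L/C$ and $L$ would in turn be trivial, which is excluded. So $H$ is commensurable with $B_\epsilon$ for some $\epsilon$, by Theorem~\ref{thm:main}.

The image of $B_\epsilon$ in $L/L^\circ$ thus has compact open closure, and we may choose $O$ so that $B_\epsilon\le H$. The group $O/C$ is a central extension of a compact group by $\bR^d$, so it splits and maps continuously onto $\bR^d$. This map kills $B_\epsilon$, which is generated by elements of finite order. It therefore kills $H$. Since $\varphi(H)$ is dense in $O$, we get $d=0$. So $L^\circ$ is compact, and after dividing by it we may assume that $L$ is totally disconnected.

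Let $L'$ be the closure of the diagonal image of $\Lambda$ in $L\times G_\epsilon$. Under either projection, the preimage in $L'$ of a compact open subgroup is the closure of the image of a subgroup commensurable with $B_\epsilon$, and so is compact. Both projections are thus proper with dense image. Hence they are open and surjective with compact kernel. The kernel of $L'\to L$ is a compact normal subgroup of $G_\epsilon$, so it is trivial. The composite $L\cong L'\to G_\epsilon$ is the required map $\pi$.
\end{proof}

\subsection{Open questions}
Our argument needs a proper non-spherical subset of $I$ to produce the group $U_J^-$, and it uses the explicit form of $\Lambda_J$ in Propositions~\ref{prop:test} and~\ref{prop:nonlinear}. In particular, it says nothing about the compact hyperbolic types.

\begin{question}
Does the conclusion of Theorem~\ref{thm:main} hold for every indecomposable generalised Cartan matrix of indefinite type?
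\end{question}

Theorem~\ref{thm:centraliser} applies to any group, but is useful only when some centraliser is non-linear. The following case therefore seems to require a different idea.

\begin{question}
Let $\Gamma$ be one of the simple lattices in a product of two trees constructed by Burger and Mozes. Is every infinite proper commensurated subgroup of $\Gamma$ commensurable with the stabiliser of a vertex in one of the two trees?
\end{question}

\end{document}
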